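\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ga}{\gamma}
\newcommand{\bga}{{\bar\gamma}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{Mass angular momentum inequality with rotating matter, arbitrary topology and arbitrary ends}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

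\begin{abstract}
We prove the sharp inequality $E\ge\sqrt{|P|^2+J_*}$ for every complete axisymmetric initial data set that has an asymptotically flat end and satisfies the dominant energy condition. Here $J_*$ is the least flux of angular momentum through a surface separating this end from the others. It is at least $|J|$ when angular momentum is conserved. Nothing is assumed about the trace of the second fundamental form, the topology, the other ends, or the rotation of the matter. For $J_*>0$ the inequality is strict if there is a second asymptotically flat end. The proof couples a Jang type equation on the orbit space to a conservation law for the lapse, and reduces the problem to the known lower bound for the energy of singular maps into the hyperbolic plane.
\end{abstract}

\section{Introduction}

If gravitational collapse ends in Kerr black holes and angular momentum is conserved, then initial data must satisfy $m\ge\sqrt{|J|}$. Axisymmetry keeps gravitational waves from carrying angular momentum, and without it the inequality is false \cite{HSW}. For simply connected maximal data with two ends, the inequality is due to Dain \cite{D}, with extensions by Chru\'sciel, Li and Weinstein \cite{C,CLW} and by Schoen and Zhou \cite{SZ}. Bryden, Khuri and Sokolowsky \cite{BKS} removed completeness and simple connectivity for certain data with a minimal boundary. Han, Khuri, Weinstein and Xiong \cite{HKWX1,HKWX2} recently settled the case of simply connected maximal data with finitely many asymptotically flat or cylindrical ends.

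Less is known without maximality. Zhou \cite{Z} treated simply connected vacuum data with two asymptotically flat ends and small $\tr_gk$. Cha and Khuri \cite{CK} reduced the two-ended case to the solvability of a coupled system. The Kerr--Newman Penrose inequality of OpenAI \cite{O2} allows any trace. It implies $m\ge\sqrt{|J|}$ for electrovacuum data on $\R^3$ minus a ball with zero linear momentum, when the boundary is an outermost, outer area-minimizing horizon satisfying an area condition.

These results need a conserved angular momentum, and they prescribe the inner ends or the inner boundary. The non-maximal ones also prescribe the topology. We remove all of these hypotheses. With the notation of Section \ref{background}, our result is the following.

\begin{theorem}[\textbf{Main Theorem 1}]\label{main1}
Let $(M,g,k)$ be a complete axisymmetric initial data set with an asymptotically flat end, satisfying the dominant energy condition. Then
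\begin{equation}\label{ineq}
E\ge\sqrt{|P|^2+J_*}.
\end{equation}
If $J_*>0$ and equality holds, then $M$ is simply connected, $M$ has no second asymptotically flat end, and $j(\eta)=0$ and $\mu=|j|$ everywhere.
\end{theorem}

\begin{corollary}\label{cor}
In Theorem \ref{main1}, put $m=\sqrt{E^2-|P|^2}$. If $j(\eta)=0$, for example in vacuum, then $m\ge\sqrt{|J|}$. More generally, if $j(\eta)$ is integrable and $\eta$ is oriented so that $J\ge0$, then
\begin{equation}\label{matter}
m^2\ge J-\frac1{8\pi}\int_M\max\{j(\eta),0\}.
\end{equation}
\end{corollary}

Thus $m^2$ bounds the total angular momentum when the matter counter-rotates, and it bounds the angular momentum of the black holes when the matter co-rotates. For smooth data as in \cite{Z} with $J\ne0$, we get $E^2-|P|^2>|J|$ with no condition on the trace.

\begin{remark}
The extreme Kerr data give equality in \eqref{ineq}. We do not prove that every case of equality with $J_*>0$ is a slice of the extreme Kerr spacetime. For maximal data with $P=0$ and with ends as in \cite{HKWX1}, this does follow from Theorem \ref{main1} and the rigidity statement of that paper.
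\end{remark}

\subsection{Background from General Relativity}\label{background}

An \emph{initial data set} is a smooth connected Riemannian 3-manifold $(M,g)$ with a smooth symmetric 2-tensor $k$. It has no boundary unless one is mentioned. Its energy and momentum densities are
\[
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\qquad j=\dv\big(k-(\tr k)g\big),
\]
and the \emph{dominant energy condition} is $\mu\ge|j|$. An end $\E$ is \emph{asymptotically flat} if it has a chart onto the exterior of a ball in which
\[
g-g_E=O_2(|x|^{-q}),\qquad k=O_1(|x|^{-1-q}),\qquad \mu,j\in L^1(\E).
\]
Here $g_E$ is the Euclidean metric and $\frac12<q<1$. We fix a number $a$ with $0<a<2q-1$. The ADM energy and momentum of $\E$ are
\[
E=\lim_{R\to\infty}\frac1{16\pi}\int_{|x|=R}(g_{ij,i}-g_{ii,j})\nu^j,\qquad
P_i=\lim_{R\to\infty}\frac1{8\pi}\int_{|x|=R}\big(k_{ij}-(\tr k)g_{ij}\big)\nu^j .
\]
The data are \emph{axisymmetric} if $g$ and $k$ are invariant under a circle action which in $\E$ is the rotation about the $x_3$-axis. We write $\eta$ for its generator.

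The angular momentum of an invariant closed surface $S$ is $J(S)=\frac1{8\pi}\int_Sk(\eta,\nu)$. Call an open invariant set $\Omega$ with piecewise smooth boundary an \emph{outer domain} if it agrees with $\E$ outside a compact subset of $M$. We define
\[
J_*=\inf_\Omega\frac1{8\pi}\int_{\partial\Omega}|k(\eta,\nu)|\ \ge\ \inf_\Omega|J(\partial\Omega)|,
\]
where $\Omega$ ranges over outer domains. If $j(\eta)$ is integrable, the total angular momentum $J=\lim J(\{|x|=R\})$ exists. With $\nu$ pointing into $\Omega$, the divergence theorem gives $J(\partial\Omega)=J-\frac1{8\pi}\int_\Omega j(\eta)$. So Corollary \ref{cor} follows from Theorem \ref{main1}.

A compact boundary $\Sigma$, with inward normal $\nu$ and mean curvature $H=\dv_\Sigma\nu$, is called \emph{strictly trapped} if $H<\tr_\Sigma k$.

\subsection{Ideas and main results}

Since the other ends are arbitrary, we can pass to the universal cover. The orbit space $Q$ is then a surface bounded by the axis. Let $\ga$ be its metric, and put
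\[
r=|\eta|,\qquad e=\eta/r,\qquad \kappa=k|_{e^\perp},\qquad p=k(e,e).
\]
The \emph{polarization} of the data is the $O(2)$-invariant pair
\[
g_0=\ga+r^2d\vartheta^2,\qquad k_0=\kappa+p\,r^2d\vartheta^2,
\]
with densities $\mu_0,j_0$. We record angular momentum by a 1-form $\beta$ on $Q$. It need not be closed, and it stays fixed while the data are deformed. The energy left over after paying for $\beta$ is
\[
\D=\min_{w\in TQ,\ |w|\le1}\Big\{\mu_0-j_0(w)-r^{-4}\big(|\beta|^2-\beta(w)^2\big)\Big\}.
\]

\begin{definition}
A \emph{crossing} is a piecewise smooth path in $Q$ joining the two half-axes of $\E$. The form $\beta$ \emph{carries} a number $\J>0$ if $r^{-2}\beta$ is continuous up to the axis, $r^{-2}\beta=O(|x|^{-1-q})$ in $\E$, and $\int|\beta(\dot c)|\ge4\J$ for every crossing $c$.
\end{definition}

\begin{definition}
Let $(M,g,k)$ be complete, simply connected and axisymmetric, with an asymptotically flat end in which $\mu\ge|j|$ near infinity. We call $(g,k,\beta)$ \emph{admissible for} $\J$ if $\beta$ carries $\J$ and $\D\ge0$.
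\end{definition}

\begin{definition}\label{reduced}
A \emph{reduced data set for} $\J$, of mass $m$, is a triple $(g,k,\beta)$ such that:
\begin{itemize}
\item[(1)] $(g,k)$ are $O(2)$-invariant data on a closed connected domain in $\R^3$ with bounded complement and smooth, strictly trapped boundary $\Sigma$, and near infinity
\begin{equation}\label{rest}
k=0,\qquad g=\Psi^4g_E,\qquad \Psi=1+\frac m{2|x|}+O_\infty(|x|^{-1-a});
\end{equation}
\item[(2)] $\beta$ carries $\J$ and $\D>0$.
\end{itemize}
\end{definition}

Schoen asked whether non-maximal data can be deformed to maximal data without changing the physical quantities (see \cite{Z}). The next theorem serves the same purpose.

\begin{theorem}[\textbf{Main Theorem 2}]\label{main2}\
\begin{itemize}
\item[(i)] Let $(g,k,\beta)$ be admissible for $\J$, and let $m>0$ satisfy $\sqrt{m^2+|P|^2}>E$. Then there are reduced data sets for $\J$ with mass arbitrarily close to $m$.
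\item[(ii)] Every reduced data set for $\J$ has mass at least $\sqrt\J$.
\end{itemize}
Consequently, admissible data satisfy $E\ge\sqrt{|P|^2+\J}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main1}]
Pass to the universal cover. If $J_*=0$, then \eqref{ineq} is the positive mass theorem for complete spin data with arbitrary ends \cite{BC,CLZ}. If $J_*>0$, the cover is admissible for $J_*$ by Lemma \ref{orbit}, and Theorem \ref{main2} applies. Equality is treated in Section \ref{equality}.
\end{proof}

Both parts of Theorem \ref{main2} rest on one elliptic system. Its first equation is a warped Jang equation \cite{BK}, with the trace taken as in \cite{CK} and with the capillary term of \cite{SY1}. The second equation is the main new ingredient. It is a conservation law for the lapse of the original slice. It gives a Harnack inequality before any gradient bound is known, and the conserved flux is what keeps the mass estimate sharp. We solve the system twice: once to create a trapped boundary, and once to obtain a mass formula like that of Brill \cite{Br}.

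Several other ideas are borrowed. We use the $2+1$ reduction of Geroch \cite{Ge}, and polarize as in \cite{O2}. The shielding functions follow \cite{LUY}. Discarding the region where a capillary graph is high follows \cite{BW,O1}. The replacement of the end is an equivariant version of that in \cite{O1}. The final lower bound is the one of \cite{HKWX1}.

Section \ref{prelim} collects the geometric identities and the energy bound. Section \ref{system} solves the system. Section \ref{deform} proves the main theorems, and the Appendix contains two gluing arguments.

\section{Preliminaries}\label{prelim}

\subsection{The orbit space}

\begin{lemma}\label{orbit}
Let $(M,g,k)$ be as in Theorem \ref{main1}, with $J_*>0$. The orbit space $Q$ of the universal cover is a simply connected surface bounded by the axis. The form $\beta=r^2*_\ga k(e,\cdot)|_{e^\perp}$ carries $J_*$, and $\D\ge\mu-\big|j|_{e^\perp}\big|\ge0$.
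\end{lemma}

\begin{proof}
The action has fixed points, so it lifts to the cover. We fix one lift of $\E$. By the slice theorem, $Q$ is a surface bounded by the axis, with cone points at the exceptional orbits. Its orbifold fundamental group is a quotient of the fundamental group of the cover, so it is trivial. As $Q$ is noncompact, this group is the free product of $\pi_1(Q)$ and the cyclic groups of the cone points. Hence $Q$ is simply connected and has no cone points (compare \cite{C}).

On a slice through the axis, $\ga,\kappa,p$ extend evenly and $r$ extends oddly, with $|dr|=1$ and $\kappa(\nabla r,\nabla r)=p$ on the axis. These are the conditions for $(g_0,k_0)$ to be smooth. The form $B=k(e,\cdot)|_{e^\perp}$ is continuous, vanishes on the axis, and satisfies $|B|\le|k|$.

Define $\omega$ by $\nabla_Ze=\omega*Z$ for $Z\perp e$. The submersion formulas give $R_g=R_{g_0}-2\omega^2$, and the horizontal part of $\dv(B\otimes e+e\otimes B)$ is $2\omega*B$. So $\mu_0=\mu+\omega^2+|B|^2$ and $j_0=j|_{e^\perp}-2\omega*B$. Therefore
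\begin{equation}\label{polar}
\mu_0-j_0(w)=\mu-j(w)+|B|^2-({*B}(w))^2+\big(\omega+{*B}(w)\big)^2 ,
\end{equation}
which gives the bound for $\D$.

Let $c$ be a crossing. Perturb it to general position and erase its loops. This increases $\int|\beta(\dot c)|$ by an arbitrarily small amount, and makes $c$ a simple arc meeting the axis only at its endpoints. Together with a large coordinate half-circle and two segments of the axis, $c$ bounds a disc. So the sphere $S$ swept out by $c$ bounds an outer domain in the cover. Its projection $\Omega$ is an outer domain in $M$, and $\partial\Omega$ lies in the projection of $S$. Hence
\[
8\pi J_*\le\int_S|k(\eta,\nu)|=2\pi\int|\beta(\dot c)|.\qedhere
\]
\end{proof}

The data $(\varphi^4g,\varphi^2k)$ have densities $\varphi^{-4}(\mu-4\Delta\varphi/\varphi)$ and $\varphi^{-2}(j+4k(\nabla\varphi,\cdot)/\varphi)$. For invariant $\varphi>0$ this change commutes with polarization. So, with $\beta$ fixed,
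\begin{equation}\label{conformal}
\varphi^4\D_{\rm new}\ge\D-4\varphi^{-1}\big(\Delta_g\varphi+|k||\nabla\varphi|\big)-(\varphi^{-8}-1)_+\,r^{-4}|\beta|^2 .
\end{equation}

\subsection{Geometry of graphs in a static spacetime}

For functions $u>0$ and $f$ on $(Q,\ga)$, put
\[
Y=u^2\nabla f,\quad N=\sqrt{u^2+|Y|^2},\quad w=\frac YN,\quad W=\frac Nu,\quad V=ru,\quad \bga=\ga+u^2df^2 .
\]
Then $\bga^{-1}=\ga^{-1}-w\otimes w$, and the area element of $\bga$ is $W$ times that of $\ga$. Let $K_\bga$ and $\bar\Delta$ be the Gauss curvature and the Laplacian of $\bga$, and set
\[
A=\kappa+p\ga,\qquad \bar S=K_\bga-\bar\Delta r/r,\qquad \bar T=r^{-4}|\beta|^2_\bga .
\]
Thus $2\bar S$ is the scalar curvature of $\bga+r^2d\vartheta^2$.

\begin{lemma}\label{identity}
Suppose that, for some functions $\phi$ and $\lambda$,
\begin{equation}\label{sys}
r^{-2}\dv(r^2Y)=N(\tr A+\phi),\qquad \dv F=0,\quad\text{where } F=\nabla(rN)-r\big(A+(1-\lambda)\phi\big)Y .
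\end{equation}
Then
\[
\bar S-\frac{\bar\Delta V}V-\bar T\ge\D+\lambda\,w(\phi)+\big(w(\lambda)+\lambda(\tr A-p)\big)\phi+\Big(\lambda-\frac{1+\lambda^2}4\Big)\phi^2 .
\]
\end{lemma}

\begin{proof}
First let $(g,k)$ be data in any dimension, and define $Y,N,w,\bar g$ from $u,f$ as above. The graph $t=f$ in the static metric $-u^2dt^2+\bar g$ has metric $g$, lapse $N$, shift $-Y$ and second fundamental form $h=\mathcal L_Yg/(2N)$. Computing the spacetime scalar curvature in the two slicings gives
\[
R_{\bar g}-2\bar\Delta u/u=R_g+|h|^2-(\tr h)^2+2N^{-1}\dv\big((\tr h)Y-\nabla N\big).
\]
For $\pi=k-(\tr k)g$ we have $N\langle\pi,h\rangle=\dv(\pi Y)-j(Y)$. Hence
\begin{equation}\label{general}
\frac{R_{\bar g}}2-\frac{\bar\Delta u}u=\mu-j(w)+\frac{|h-k|^2-(\tr(h-k))^2}2-\frac1N\dv\big(\nabla N-kY-\tr(h-k)Y\big).
\end{equation}

We apply \eqref{general} to the two-dimensional data $(r^2\ga,rA)$, with $V$ in place of $u$. The vector field $Y$ is unchanged, the lapse is $rN$, the new metric is $r^2\bga$, and $\tr(h-k)=\phi/r$ by \eqref{sys}. We have
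\[
\mu_0=K_\ga-\Delta r/r+\det\kappa+p\tr\kappa,\qquad j_0=\dv\kappa-d(\tr\kappa+p)+(\kappa-p\ga)(\nabla\log r,\cdot).
\]
So the densities of $(r^2\ga,rA)$ are $r^{-2}(\mu_0+|d\log r|^2+p^2)$ and $r^{-1}(j_0+2p\,d\log r)$. Also $r^2K_{r^2\bga}=\bar S+|d\log r|_\bga^2$, and $|h-k|^2\ge\frac12(\tr(h-k))^2$ in dimension two. Multiplying \eqref{general} by $r^2$, and writing $y=w(\log r)-p$, we get
\[
\bar S-\frac{\bar\Delta V}V\ge\mu_0-j_0(w)+y^2-\frac{\phi^2}4+\frac1{rN}\dv(r\lambda\phi Y).
\]
By \eqref{sys} the last term is $w(\lambda\phi)+\lambda\phi(\tr A+\phi-p-y)$. Finally, $y^2-\lambda\phi y\ge-\lambda^2\phi^2/4$ and $\mu_0-j_0(w)\ge\D+\bar T$.
\end{proof}

\subsection{The reduced energy}

On the half-plane $\{\zeta=\rho+iz:\rho\ge0\}$, consider
\[
\M(U,v)=\frac14\int\rho\big(|\nabla U|^2+e^{4U}\rho^{-4}|\nabla v|^2\big)\,d\rho\,dz .
\]

\begin{theorem}[\cite{CLW,KW,HKWX1}]\label{known}
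Let $\zeta_1,\dots,\zeta_l$ lie on the axis. Let $U,v$ be smooth away from these points, as axisymmetric functions on $\R^3$. Suppose that $U=0$ near infinity and $U=2\log|\zeta-\zeta_i|$ near $\zeta_i$. Suppose that $v$ is locally constant near the rest of the axis, and homogeneous of degree zero near each $\zeta_i$ and near infinity. If the values of $v$ on the two unbounded pieces of the axis differ by $4\J>0$, then $\M(U,v)\ge\sqrt\J$.
\end{theorem}

Indeed, by \cite{CLW} and \cite[Theorem 4.1]{KW}, $\M(U,v)$ is at least the energy $\mathcal F$ of the singular harmonic map with the same punctures and axis values. The bound $\mathcal F\ge\sqrt\J$ is the main result of \cite[Sections 2 and 6]{HKWX1}. We need a version in which the punctures are short slits.

\begin{lemma}\label{slits}
Let $U,v$ be locally Lipschitz on the closed half-plane minus at most $l$ horizontal segments contained in $\{\rho\le\ep\}$. Suppose that $U=O_1(|\zeta|^{-1})$ and $|\nabla v|=O(\rho^2|\zeta|^{-1-q})$ at infinity. Suppose that $v$ is locally constant on the axis, and that its values on the unbounded pieces differ by $4\J>0$. If $\ep$ is small in terms of $l$, then
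\[
\sqrt\J\le\big(1+C_l/|\log\ep|\big)\M(U,v)+C_l\sqrt\ep .
\]
\end{lemma}

\begin{proof}
Let $z_i$ be the heights of the segments, and let $\mathsf e$ be the integrand of $\M$. Consider the radii $\ell\in[2\ep,\sqrt\ep]$ for which no $|z_i-z_j|$ lies in $[\ell/2,2\ell]$. They have measure at least $\frac12|\log\ep|-C_l$ for $d\ell/\ell$. So one of them satisfies
\[
\sum_i\ell\int_{|\zeta-iz_i|=\ell}\mathsf e\le C_l\,\M(U,v)/|\log\ep| .
\]
Among the points $iz_i$, choose a maximal family $\{\zeta_i\}$ with mutual distances above $2\ell$. The half-discs of radius $\ell$ about these points are disjoint and contain all the segments. In each half-disc, extend $v$ and $U-2\log|\zeta-\zeta_i|$ homogeneously of degree zero from the half-circle. In polar coordinates, the new energy of the half-disc is seen to be at most $2\ell+\ell\int_{|\zeta-\zeta_i|=\ell}\mathsf e$.

The remaining changes cost arbitrarily little. Cut off $U-2\log|\zeta-\zeta_i|$ in a tiny disc about $\zeta_i$. Cut off $U$ at a large radius $R$, and extend $v$ homogeneously from there, at a cost $O(R^{1-2q})$. Compose $v$ with a 1-Lipschitz function that is close to the identity and constant near each axis value of $v$. This does not raise the energy and changes $\J$ only slightly. Finally mollify, using only the angle where $v$ is homogeneous, and apply Theorem \ref{known}.
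\end{proof}

We also use Gr\"otzsch's inequality \cite[Chapter 4]{A}. If a Lipschitz function $\chi$ on $\mathbb C$ vanishes outside a disc of radius $R$ and equals $1$ on a continuum of diameter $d$, then
\begin{equation}\label{grotzsch}
\int|\nabla\chi|^2\ge\frac{2\pi}{\log(8R/d)} .
\end{equation}

\section{The lapse--graph system}\label{system}

In this section $(g,k)$ satisfies (1) of Definition \ref{reduced}, and $\Sigma$ may be empty. Let $\Pi$ be the part of the domain in the plane $x_2=0$, so that $Q=\Pi\cap\{x_1\ge0\}$. Replacing the circle orbits by 2-spheres gives a smooth Riemannian 4-manifold
\[
(X,G),\qquad G=\ga+r^2g_{S^2}.
\]
Even functions and vector fields on $\Pi$ correspond to $SO(3)$-invariant ones on $X$, and $\dv_G=r^{-2}\dv(r^2\,\cdot\,)$. On such vector fields, $A$ acts as the smooth tensor $\kappa+pr^2g_{S^2}+pG$. We also write $\Sigma$ for the boundaries of $\Pi$ and $X$.

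Fix $\Lambda>\max|\tr A|$. Fix a smooth invariant function $0<\lambda\le1$, equal to $1$ near infinity, such that
\begin{equation}\label{lambda}
H<\tr_\Sigma k-\lambda\Lambda\qquad\text{on }\Sigma .
\end{equation}
Let $\K$ be a compact set containing $\Sigma$ and the supports of $k$ and $1-\lambda$.

\subsection{Linear theory}

\begin{lemma}\label{linear}
Let $b$ be a bounded invariant vector field supported in $\K$. There is a unique weak solution $N$ of
\[
\dv\big(\nabla(rN)-rNb\big)=0,\qquad\langle\nabla(rN)-rNb,\nu\rangle=0\ \text{ on }\Sigma,
\]
with $rN=x_1(1+O_\infty(|x|^{-2}))$ at infinity. It satisfies $C^{-1}\le N\le C$ and $\|N\|_{C^\alpha}\le C$, and $|\nabla N|\le C|x|^{-2}$ outside a fixed compact set. The constants depend on $b$ only through $\|b\|_\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of odd functions on $\Pi$ with finite Dirichlet integral. We look for $n=rN$ in $x_1+\mathcal H$. Since $x_1$ is harmonic near infinity, this is a Fredholm problem of index zero.

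Suppose that $n\in\mathcal H$ solves the homogeneous problem. Testing on $Q$ with $\min(n_+,\ep)$ gives
\[
\|\nabla\min(n_+/\ep,1)\|_{L^2(Q)}\le\|b\|_{L^2(\{0<n<\ep\})}\to0\qquad\text{as }\ep\to0.
\]
So $n_+=0$ on $Q$, and likewise $n_-=0$. This proves existence and uniqueness. The solution is harmonic near infinity, so it has the stated expansion. In particular $n_-|_Q$ has compact support, and the same test shows that $n\ge0$ on $Q$.

The norm of $n-x_1$ is bounded in terms of $\|b\|_\infty$. Otherwise we could normalize, take a weak$^*$ limit of the fields $b$, and use the energy estimate and Rellich's theorem to get a nonzero homogeneous solution. So the expansion at infinity is uniform.

By Hardy's inequality $N$ is bounded in $H^1_{\rm loc}(X)$. On $X$ it solves
\begin{equation}\label{Neq}
\dv_G(\nabla N-Nb)+\frac{\Delta_\ga r+b(r)}r\,N=0,\qquad \partial_\nu N=\big(\langle b,\nu\rangle-\partial_\nu\log r\big)N\ \text{ on }\Sigma .
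\end{equation}
Here $\Delta_\ga r/r$ and $\partial_\nu\log r$ are smooth, and $1/r\in L^{5/2}_{\rm loc}(X)$ with $\frac52>\frac12\dim X$. So the De Giorgi--Nash--Moser estimates and the Harnack inequality hold up to $\Sigma$. Since $N\to1$ uniformly, they give the remaining bounds.
\end{proof}

\subsection{Existence of solutions}

We take $(N,f)$ as the unknowns, so that $u^2=2N^2/\big(1+\sqrt{1+4N^2|\nabla f|^2}\big)$. The map $\nabla f\mapsto Y$ is the inverse of the gradient of the strictly convex function $-\frac12\log(N^2-|Y|^2)$. Hence the first equation in \eqref{sys} is elliptic in $f$.

\begin{theorem}\label{exist}
For $0<\tau\le1$, the system \eqref{sys} with
\[
\phi=\tau f,\qquad \phi|_\Sigma=-\Lambda,\qquad\langle F,\nu\rangle|_\Sigma=0
\]
has a smooth invariant solution with the following properties. The constants $C,C_0$ do not depend on $\tau$.
\begin{itemize}
\item[(a)] $C^{-1}\le N\le C$, $\ u^2\ge\tau/C$, $\ |\phi|\le C/(1+|x|)$, and $|u\,\partial_\nu u|\le C$ on $\Sigma$. In particular $W\le C\tau^{-1/2}$ and $|d\phi|_\bga=\tau|w|/u\le C\tau^{1/2}$.
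\item[(b)] $f$ and its derivatives decay exponentially, and $V=x_1(1+O_\infty(|x|^{-2}))$.
\item[(c)] $\bar S-\bar\Delta V/V-\bar T\ge\D-C_0|\phi|\mathbf 1_\K$ wherever $\beta$ is defined.
\item[(d)] $\int_Q\bar\Delta V=-\int_{\Sigma\cap Q}\partial_{\bar\nu}V$, where the measures and the normal are those of $\bga$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $X_R=X\cap\{|x|\le R\}$ with $R$ large. For $0\le t\le1$, consider on $X_R$ the problem
\begin{equation}\label{homotopy}
\dv_GY=N\theta,\qquad\theta=t\tr A+\phi,\qquad\phi|_\Sigma=-t\Lambda,\qquad\phi|_{|x|=R}=0,
\end{equation}
where $N$ is given by Lemma \ref{linear} with
\[
b=(A-\tr A+\theta-\lambda\phi)\,w .
\]
For $t=1$ this is \eqref{sys}. We first estimate smooth solutions, uniformly in $t,\tau,R$.

\emph{Step 1: height and lapse.} At a critical point of $f$ we have $\dv_GY=u^2\Delta_Gf$. So the maximum principle gives $|\phi|\le t\Lambda$. Since $|w|<1$, the field $b$ is uniformly bounded, and Lemma \ref{linear} bounds $N$.

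\emph{Step 2: an interior minimum of $u$.} We compute on $X$, with $h=\mathcal L_YG/(2N)$. We have
\[
\nabla_iY_j-\nabla_jY_i=2(Y_j\nabla_i\log u-Y_i\nabla_j\log u).
\]
At the minimum, this and $N^2=u^2+|Y|^2$ give $\nabla Y=Nh$ and $\nabla N=Nhw$. Differentiating once more and using $\nabla^2u\ge0$,
\begin{align*}
\tfrac12\Delta N^2\ge\tfrac12\Delta|Y|^2&=|\nabla Y|^2+Y(\dv Y)+{\rm Ric}(Y,Y)+2\big(|Y|^2\Delta\log u-\nabla^2\log u\,(Y,Y)\big)\\
&\ge N^2|h|^2+Y(N\theta)+{\rm Ric}(Y,Y).
\end{align*}
Therefore
\[
\Delta N/N\ge|h|^2-|hw|^2+w(\phi)-C(1+|h|).
\]
For an invariant vector field $Z$, the quotient $Z(r)/r$ is a component of $\nabla Z$. So \eqref{Neq} gives
\[
\Delta N/N\le(1-\lambda)\,w(\phi)+C(1+|h|).
\]
Since $\tr h=\theta$ is bounded and $\dim X=4$, we have $|hw|^2\le\frac34|h|^2+C(1+|h|)$. Combining the three inequalities, $\lambda w(\phi)\le C$. As $w(\phi)=\tau(N^2-u^2)/(Nu^2)$, we get $u^2\ge\tau/C$.

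\emph{Step 3: a boundary minimum of $u$.} On $\partial X_R$ we have $Y=Nw_\nu\nu$, where $w_\nu=\langle w,\nu\rangle$. Hence $h(\nu,\nu)=\theta-w_\nu H_G$, where $H_G$ is the mean curvature in $X$, and
\[
N^{-2}u\,\partial_\nu u=\partial_\nu\log N-w_\nu\theta+w_\nu^2H_G .
\]
At a minimum this is nonnegative. On $|x|=R$ we have $\theta=0$, $H_G\le-2/R$ and $|\nabla N|\le CR^{-2}$, so $w_\nu^2\le C/R$. On $\Sigma$ we have $H_G=H+\partial_\nu\log r$ and $\tr A-A(\nu,\nu)=\tr_\Sigma k$. So \eqref{Neq} gives
\[
N^{-2}u\,\partial_\nu u=w_\nu^2H-w_\nu(\tr_\Sigma k+\lambda\phi)-(1-w_\nu^2)\,\partial_\nu\log r .
\]
This bounds $|u\,\partial_\nu u|$ on $\Sigma$. Since $f$ takes its minimum on $\Sigma$, we have $w_\nu\ge0$ there. By \eqref{lambda}, the right side is negative when $w_\nu$ is near $1$. In both cases $u=N\sqrt{1-w_\nu^2}\ge1/C$ at the minimum.

\emph{Step 4: existence.} Now fix $\tau$. We have $|\nabla f|\le C/\tau$. So \eqref{homotopy} is a uniformly elliptic equation in divergence form, with bounded right side and H\"older dependence on the point. This bounds $f$ in $C^{1,\alpha}$ up to the boundary \cite{L}, and hence $b$ in $C^\alpha$. The function $Nb(r)$ is $C^\alpha$ and vanishes on the axis. Radial integration from the axis then writes $Nb(r)/r$ as the divergence of a $C^\alpha$ field. Schauder estimates now bound $N$ in $C^{1,\alpha}$, then $f$ and $N$ in $C^{2,\alpha}$, and so on.

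Given invariant $(\log N_0,f_0)\in C^{1,1/2}(X_R)^2$, solve the linear Dirichlet problem
\[
\frac{\partial Y^i}{\partial f_j}\nabla^2_{ij}f+\frac{\partial u^2}{\partial N}\langle\nabla N_0,\nabla f\rangle-\tau N_0f=tN_0\tr A .
\]
Here the coefficients are evaluated at $(N_0,\nabla f_0)$, and the boundary values are those of \eqref{homotopy}. Form $b$ from $(N_0,f)$, and let $N$ be given by Lemma \ref{linear}. The map $(\log N_0,f_0)\mapsto(\log N,f)$ is continuous and compact. It is constant for $t=0$, because then $f=0$ and $b=0$. Its fixed points are smooth and obey the bounds above. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} gives a solution for $t=1$.

\emph{Step 5: the end.} As a function of $N$ and $\log|\nabla f|$, the length $|Y|$ is bounded and has bounded first derivatives. So for $f_1=C_1/(\tau|x|)$ we have $|\dv_GY(N,\nabla f_1)|\le C/|x|$ outside a fixed compact set, with $C$ independent of $C_1$ and $\tau$. For large $C_1$, the maximum principle gives $|f|\le f_1$ there. Letting $R\to\infty$ along a subsequence, we get a solution on $X$ satisfying (a).

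Near infinity $f$ solves a homogeneous linear equation with bounded coefficients and zeroth order term $-\tau Nf$. Comparison with $e^{-\ep|x|}$ for small $\ep$, and local estimates, give (b). Part (c) follows from Lemma \ref{identity}, because $w(\phi)\ge0$, and because $\lambda=1$ and $k=0$ outside $\K$.

For (d), compare the $\bga$-gradient of $V$ with the divergence free field $F$. Their fluxes through large half-circles differ by an exponentially small amount. Along the axis, $Y$ is tangent to the axis. If $d\ell$ denotes $\ga$-arclength, their inward fluxes there are $uW\,d\ell$ and $N\,d\ell$, which are equal. Finally, $F$ has no flux through $\Sigma$.
\end{proof}

We will use conformal coordinates for $\bga$. By (b), its conformal structure extends smoothly over infinity. The parallel slit theorem \cite[Chapter VII]{Ne} gives a unique conformal map
\[
\zeta=\rho+iz=x_1+ix_3+O_\infty(|x|^{-1})
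\]
from the interior of $(\Pi,\bga)$ onto the plane minus horizontal slits, one for each boundary curve. By uniqueness $\rho$ is odd. So $\rho=x_1(1+O_\infty(|x|^{-2}))$, and $\rho>0$ on $Q$ off the axis. The map is smooth up to $\Sigma$, where $\partial_{\bar\nu}\rho=0$. Its derivative vanishes only at the tips of the slits, and these are simple zeros off the axis.

\section{Deformation method}\label{deform}

\subsection{Existence of reduced data}\label{partone}

\begin{proof}[Proof of Theorem \ref{main2}(i)]
By Lemma \ref{end}, we may assume that \eqref{rest} holds with mass close to $m$, and that $\D\ge c|x|^{-3-a}$ in $\E$ for some $c>0$. The mass will not change again.

\emph{Step 1: truncation.} By completeness there is a smooth invariant function $d\ge0$ that vanishes on $\E$, is proper on $M\setminus\E$, and has $|\nabla d|\le1$. Let $\chi$ be an invariant cutoff equal to $1$ on $M\setminus\E$ and to $0$ near infinity in $\E$. For a large regular value $L$ of $d$, let $\Omega$ be the component of $\{d<L\}$ containing $\E$. On $\Omega$, put
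\[
\psi_1=\frac{16\chi}{L-d},\qquad\D_1=\frac\D4+\frac{\psi_1^2}{16}.
\]
If $L$ is large enough, then $|d\psi_1|\le\psi_1^2/16+16|d\chi|/L\le\D_1$. Moreover $\D_1$ has a positive lower bound on each bounded part of $\Omega$.

Since $Q$ is simply connected, the orbit space of $\overline\Omega$ is a half-plane with finitely many discs, and half-discs along the edge, removed. So we can view the polarized data on $\overline\Omega$ as $O(2)$-invariant data on a domain in $\R^3$. We extend them invariantly to $\R^3$, with no energy condition outside $\Omega$, and apply Theorem \ref{exist} with $\Sigma=\emptyset$.

\emph{Step 2: shielding.} Choose $\delta>0$ with $C_0\delta\le\D_1/2$ on $\K\cap\Omega$. Let $\psi_2\ge0$ be a smooth function of $\phi\in(-\delta,\delta)$, equal to $0$ for $|\phi|\le\delta/2$ and to $1/(\delta-|\phi|)$ near $|\phi|=\delta$. By Theorem \ref{exist}(a), its support lies in a bounded set independent of $\tau$, and $|d\psi_2|_\bga\le C\sqrt\tau(1+\psi_2^2)$. Fix $\tau$ so small that $|d\psi_2|_\bga\le\psi_2^2/16+\D_1/2$. Then $\psi=\psi_1+\psi_2$ tends to infinity at the boundary of $\Omega\cap\{|\phi|<\delta\}$, and
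\[
|d\psi|_\bga+C_0|\phi|\mathbf 1_\K\le\tfrac18\psi^2+\tfrac12\D .
\]
Take a regular value $\psi_0>12\sup_\Omega\sqrt\D$ of $\psi$, and put $\tilde\psi=\psi/(1-\psi/\psi_0)$ on $\{\psi<\psi_0\}$. Then $d\tilde\psi=(1-\psi/\psi_0)^{-2}d\psi$. Treating the cases $\psi^2\ge4\D$ and $\psi^2<4\D$ separately, we get
\[
|d\tilde\psi|_\bga+C_0|\phi|\mathbf 1_\K\le\tfrac14\tilde\psi^2+\tfrac34\D .
\]
By Theorem \ref{exist}(c),
\begin{equation}\label{shield}
\bar S-\frac{\bar\Delta V}V-\bar T+\tfrac12\tilde\psi^2-|d\tilde\psi|_\bga\ge\tfrac14\big(\D+\tilde\psi^2\big)>0 .
\end{equation}

\emph{Step 3: removal of the weight $V$.} We claim that there is a function $\sigma$, smooth on the closed half-plane, with
\begin{equation}\label{sigma}
\bar\Delta\sigma+|d\sigma|_\bga^2=\bar\Delta V/V,\qquad\sigma=0\text{ on the axis},\qquad\sigma=O_2(|x|^{-2}).
\end{equation}
We work with the flat metric $|d\zeta|^2$; there are no slits here. The potential $\mathcal V=\Delta V/V$ is smooth and decays exponentially. For $\xi$ with compact support in the open half-plane,
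\[
\int|\nabla\xi|^2+\mathcal V\xi^2=\int V^2|\nabla(\xi/V)|^2 .
\]
By Fatou's lemma, and since $V\notin\mathcal H$, the left side is positive on $\mathcal H\setminus\{0\}$. It is a compact perturbation of the Dirichlet form, so it is coercive. Hence there is $\xi\in\mathcal H$ such that $\Theta=1+\xi$ solves $\Delta\Theta=\mathcal V\Theta$ on the half-plane. Green's representation gives $\xi=c_1\rho/|\zeta|^2+O_2(|\zeta|^{-2})$. Testing with the negative part of $\Theta$, and using the strong maximum principle, we see that $\Theta>0$.

Now integrate $\dv(V\nabla\xi-\xi\nabla V)=\Delta V$ over the half-plane. The left side gives $-\pi c_1$, and the right side gives $0$ by Theorem \ref{exist}(d). So $c_1=0$, and $\sigma=\log\Theta$ satisfies \eqref{sigma}.

\emph{Step 4: the new data.} For a function $t$, consider
\begin{equation}\label{newdata}
\hat g=e^{2t}\big(e^{2\sigma}\bga+r^2d\vartheta^2\big),\qquad\hat k=\tfrac12e^{-\sigma-t}\tilde\psi\,\hat g .
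\end{equation}
With all operators taken for $\bga$, these data satisfy
\begin{equation}\label{newD}
e^{2\sigma+2t}\hat\D\ge\bar S-\Delta\sigma-\frac2r\dv(r\nabla t)-|dt|^2-e^{-4t}\bar T+\tfrac34\tilde\psi^2-|d\tilde\psi|-\tilde\psi\,|d(\sigma+t)| .
\end{equation}
Take $t=0$. By \eqref{shield}, \eqref{sigma} and $\tilde\psi|d\sigma|\le|d\sigma|^2+\frac14\tilde\psi^2$, the right side is at least $\frac14(\D+\tilde\psi^2)$.

As $\psi'\uparrow\psi_0$, the level sets $\{\psi=\psi'\}$ have bounded mean curvature, while the trace $e^{-\sigma}\tilde\psi$ of $\hat k$ along them tends to infinity. So for $\psi'$ near $\psi_0$, the unbounded component of $\{\psi\le\psi'\}$ has strictly trapped boundary. Its crossings are crossings of $Q$, so $\beta$ still carries $\J$. It remains to restore \eqref{rest} and smoothness along the axis. This is done in Lemma \ref{smooth}.
\end{proof}

\subsection{The mass of reduced data}

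\begin{proof}[Proof of Theorem \ref{main2}(ii)]
Apply Theorem \ref{exist} to the reduced data. Choose $0<\delta<\Lambda$ with $C_0\delta\le\frac12\min_\K\D$. The set $\{|\phi|\ge\delta\}$ contains $\Sigma$, and outside it
\begin{equation}\label{good}
\bar S-\bar\Delta V/V-\bar T\ge\D/2 .
\end{equation}
The set $\{|\phi|\ge\delta/8\}$ lies in a compact set $\K'$ independent of $\tau$. In this proof, operators and measures are those of $\bga$ unless stated otherwise, and constants do not depend on $\tau$.

\emph{Step 1: a mass formula.} Define $U,\alpha,s$ by
\[
r=\rho e^{-U},\qquad|\nabla\rho|=e^{U-\alpha},\qquad V=\rho e^s .
\]
Then $\alpha=0$ on the axis. Away from the tips we have $\Delta\rho=0$ and $K_\bga=\Delta(U-\alpha)$. Hence
\[
\rho\big(\bar S+|\nabla U|^2\big)=\dv\big(\rho\nabla(2U-\alpha)+\alpha\nabla\rho\big),\qquad
\rho\frac{\Delta V}V=\dv(\rho\nabla s+s\nabla\rho)+\rho|\nabla s|^2 .
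\]
It follows that
\[
\rho\Big(\bar S-\frac{\Delta V}V+|\nabla U|^2+|\nabla s|^2\Big)+\Delta V
=\dv\Big(\rho\nabla(2U-\alpha)+(V-\rho)\nabla s+(\alpha+e^s-1-s)\nabla\rho\Big).
\]
We integrate this over $Q$. There are four boundary contributions.
\begin{itemize}
\item At infinity, $U=-m/|x|+O_1(|x|^{-1-a})$ and $\alpha,s=O_1(|x|^{-2})$. The contribution is $4m$.
\item The axis contributes $-\int(e^s-1-s)\,dz\le0$.
\item We have $2U-\alpha=\log|\nabla\rho|+\log\rho-\log r$. So each tip contributes $-\pi\rho\le0$.
\item On $\Sigma$ we have $\partial_{\bar\nu}\rho=0$ and $\partial_{\bar\nu}\log|\nabla\rho|=-\bar\varkappa$, where $\bar\varkappa=\dv_\Sigma\bar\nu$. The contribution is
\[
\int_{\Sigma\cap Q}\rho\big(\bar\varkappa+\partial_{\bar\nu}\log(r^2u)\big)-\int_{\Sigma\cap Q}\partial_{\bar\nu}V .
\]
\end{itemize}
The last integral cancels $\int_Q\Delta V$, by Theorem \ref{exist}(d). Since $f$ is constant on $\Sigma$, the metrics $\bga$ and $\ga$ agree along $\Sigma$, $\bar\nu=\nu/W$, and $W\bar\varkappa$ is the geodesic curvature for $\ga$. Using parts (a) and (c) of Theorem \ref{exist}, we conclude that
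\begin{equation}\label{brill}
\int_Q\rho\big(|\nabla U|^2+\bar T\big)\le4m+C\tau^{-1/2}\ep_\tau,\qquad\ep_\tau=\max_{\{|\phi|\ge\delta\}}\rho .
\end{equation}
The next two steps show that $\ep_\tau$ is exponentially small.

\emph{Step 2: reaching the axis.} Let $x\in Q$ with $|\phi(x)|\ge\delta$, and let $Z$ be the component of $\{|\phi|\ge\delta/4\}$ in $\Pi$ that contains $x$. We claim that $Z$ meets the axis when $\tau$ is small.

The set $Z$ contains a point where $|\phi|=\delta/2$. Since $|d\phi|\le C\sqrt\tau$, the closed ball of radius $c/\sqrt\tau$ about this point lies in $Z\cap\{|\phi|<\delta\}$. Suppose that the ball misses the axis. For $\omega=\log(rV)$, inequality \eqref{good} gives
\[
K_\bga-\Delta\omega=\bar S-\frac{\Delta V}V+|\nabla\log r|^2+|\nabla\log V|^2\ge c_0+\tfrac12|\nabla\omega|^2,\qquad c_0=\tfrac12\min_{\K'}\D .
\]
As in \cite{SY2}, take a shortest curve for $e^{2\omega}\bga$ from the center of the ball to its boundary, parametrized by $\bga$-arclength. Let $\xi$ vanish at its endpoints. The second variation with test function $e^{\omega/2}\xi$ gives
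\[
0\le\int\big(\xi'+\tfrac12\omega'\xi\big)^2-\big(c_0+\tfrac12\omega'^2\big)\xi^2\le\int2\xi'^2-c_0\xi^2 .
\]
So the curve has length at most $\pi\sqrt{2/c_0}$. This is impossible for small $\tau$, which proves the claim.

\emph{Step 3: capacity.} We first show that $\zeta(\{|x|\le1/\tau\})$ has diameter $d_\tau\le C/\tau$. Outside $\K$ we have $\dv_G(fY)=Y(f)+\tau Nf^2$, and $Y(f)=W^2-1$. So the $G$-integral of $W^2-1$ outside a fixed ball is at most $C/\tau$. We use this where $|x_1|\ge1$, and $W\le C\tau^{-1/2}$ where $|x_1|\le1$, to get
\[
\int_{|x|\ge1/\tau}(W-1)|x|^{-2}\,dx_1dx_3\le C .
\]
For large $R$ put $\ell=\log(R\tau)$. The function $\log(R/|x|)/\ell$, truncated to $[0,1]$, therefore has Dirichlet integral at most $(2\pi\ell+C)/\ell^2$. By conformal invariance and \eqref{grotzsch}, $\log(16R/d_\tau)\ge\ell-C$. So $d_\tau\le C/\tau$.

Now let $\chi$ be a fixed Lipschitz function of $\phi$, equal to $0$ for $|\phi|\le\delta/8$ and to $1$ for $|\phi|\ge\delta/4$. It is supported in $\K'$, and its Dirichlet integral is at most $C\tau\cdot\tau^{-1/2}$. It equals $1$ near $\Sigma$, so it defines a Lipschitz function on the whole $\zeta$-plane. By Step 2 it equals $1$ on a continuum $\zeta(Z)$ of diameter at least $\rho(x)$. Then \eqref{grotzsch} gives
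\[
\ep_\tau\le C\tau^{-1}e^{-c/\sqrt\tau}.
\]

\emph{Step 4: a substitute for the twist potential.} For $x\in Q$, let
\[
v(x)=\min\Big\{4\J,\ \inf_c\int_c|\beta|_\bga\Big\},
\]
where $c$ ranges over paths in $Q$ from the lower half-axis to $x$. Then $v$ is locally Lipschitz and $|dv|\le|\beta|$ almost everywhere. It is locally constant on the axis. It equals $0$ on the lower half-axis and, since $\beta$ carries $\J$, it equals $4\J$ on the upper one. By conformal invariance and \eqref{brill},
\[
\M(U,v)\le m+C\tau^{-1/2}\ep_\tau .
\]
The slits lie in $\{\rho\le\ep_\tau\}$, and their number does not depend on $\tau$. We apply Lemma \ref{slits} and let $\tau\to0$, obtaining $\sqrt\J\le m$.
\end{proof}

\subsection{The case of equality}\label{equality}

We finish the proof of Theorem \ref{main1}. Let $J_*>0$, and work on the universal cover with $\beta$ as in Lemma \ref{orbit}. If $M$ is not simply connected, or has a second asymptotically flat end, then the cover has a second asymptotically flat end $\E'$. If $j(\eta)\ne0$ or $\mu>|j|$ at some point, then $\D>0$ on a small closed ball $B$. We show that in both cases the energy can be lowered among admissible data.

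Consider the inequality
\begin{equation}\label{sub}
\Delta\xi\ge|k||\nabla\xi|+3|k|^2\xi .
\end{equation}
It is preserved by sums and by averaging over the circle action. Let $\xi_1\ge0$ be smooth, supported in $\E$, and equal to $|x|^{-1}+|x|^{-1-a}$ near infinity. It satisfies \eqref{sub} outside a compact set $\K_1$.

Let $\mathcal O$ be a smooth connected open set that contains $\K_1$ and either $B$ or $\E'$, and is otherwise bounded. Choose a smooth function $\varkappa>|k|$, with $\varkappa=O(|x|^{-1-q})$ in $\E'$ in the second case. Solve
\[
\Delta y=2\big(\varkappa^2|\nabla y|^2+9\varkappa^4y^2\big)^{1/2},
\]
with $y=0$ on $\partial\mathcal O$, and with $y=1$ on $\partial B$ or on a large sphere in $\E'$. The constants $0$ and $1$ are a subsolution and a supersolution. In the second case let the sphere tend to infinity. The limit is nonzero, because $1-(R/|x|)^a$ is a lower barrier in $\E'$ for large fixed $R$. In both cases $y$ is positive and smooth in the interior.

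Let $\Xi\ge0$ be smooth and convex, vanishing near $0$ and positive on $y(\K_1)$. Then $y\,\Xi'(y)>\Xi(y)$ wherever $\Xi(y)>0$. So $\xi_2=\Xi(y)$, extended by zero outside $\mathcal O$, satisfies \eqref{sub} off $B$, with a uniform strict inequality on $\K_1\setminus B$. We extend it smoothly and nonnegatively into $B$. For large $C$, the average $\xi$ of $\xi_1+C\xi_2$ is bounded and nonnegative. It equals $\xi_1$ near infinity in $\E$, and it satisfies \eqref{sub} except on a compact set where $\D>0$.

Put $\varphi=1-\ep\xi$. For small $\ep$ we have $\varphi^{-8}-1\le9\ep\xi$, and also $r^{-4}|\beta|^2\le|k|^2$. By \eqref{conformal}, the triple $(\varphi^4g,\varphi^2k,\beta)$ is admissible for $J_*$. Its energy is $E-2\ep$ and its momentum is $P$. Theorem \ref{main2} gives $E-2\ep\ge\sqrt{|P|^2+J_*}$, so \eqref{ineq} is strict. \qed

\section{Appendix}

\subsection{Replacement of the end}

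We follow the scheme of \cite{O1}: glue to a boosted Schwarzschild slice, bend it to rest, and repair the error conformally. Here the symmetry and the form $\beta$ must also be kept.

\begin{lemma}\label{end}
Let $(g,k,\beta)$ be admissible for $\J$, and let $m>0$ satisfy $E':=\sqrt{m^2+|P|^2}>E$. Then there are admissible data with the same $\beta$ which, in a new chart near infinity, satisfy \eqref{rest} and $\D\ge c|x|^{-3-a}$ for some $c>0$. Their mass can be taken arbitrarily close to $m$.
\end{lemma}

\begin{proof}
By symmetry $P$ is parallel to the axis. Let $(t,y)$ be isotropic coordinates for the Schwarzschild spacetime of mass $m$. For a suitable $|\upsilon|<1$, the slice $t=\upsilon y_3$ has energy $E'$ and momentum $P$ in the chart $x=(y_1,y_2,\sqrt{1-\upsilon^2}\,y_3)$.

\emph{Gluing.} Write $\mathbf u=(g-g_E,\ k-(\tr_{g_E}k)g_E)$, and let $\mathbf u'$ be the corresponding pair for this slice. The linearized constraint operator is
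\[
\mathcal L(h,\pi)=\big(\tfrac12\partial_i\partial_j(h_{ij}-\delta_{ij}\tr h),\ \partial_j\pi_{ij}\big),
\]
and $(\mu,j)=\mathcal L\mathbf u+O(|x|^{-2-2q})$. Let $\chi$ be a radial cutoff that falls from $1$ to $0$ inside the annulus $R<|x|<2R$. Then
\[
\mathcal L\big(\chi\mathbf u+(1-\chi)\mathbf u'\big)=\chi\mathcal L\mathbf u+(1-\chi)\mathcal L\mathbf u'+\mathbf e,\qquad\mathbf e=O_1(R^{-2-q}).
\]
Since $\mathcal L(\mathbf u-\mathbf u')$ is integrable, integration by parts gives $\int\mathbf e\to(8\pi(E'-E),0)$ as $R\to\infty$. In the same way, the moments of the scalar part against linear functions, and of the vector part against rotations, are bounded by $C+C\int_{\E\cap\{|x|<2R\}}|x||\mathcal L(\mathbf u-\mathbf u')|=o(R)$. So we can write $\mathbf e=(e_+,0)+\mathbf e'+\mathbf e''$, with all terms supported in the annulus. Here $e_+\ge0$ is radial, $\mathbf e'=o(R^{-3})$, and $\mathbf e''=O_1(R^{-2-q})$ has all ten moments equal to zero.

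Let $\mathcal B$ be the Bogovski\u\i{} operator of the annulus \cite[Section III.3]{Ga}. It inverts the divergence on smooth, compactly supported functions of mean zero, preserves compact support, and gains one derivative in $L^4$. Write $\mathbf e''=(e_0,e_i)$. The tensor $(\mathcal B(\mathcal Be_0)_i)_j$ has double divergence $e_0$, and so does its symmetric part. Put $T_{ij}=(\mathcal Be_i)_j$ and $C_{ijl}=(\mathcal BT_{[ij]})_l$. Then the symmetric tensor $T_{(ij)}+\partial_l(C_{ilj}+C_{jli})$ has divergence $e_i$. The moment conditions make each use of $\mathcal B$ legitimate.

By scaling and Sobolev embedding, we get a solution of $\mathcal L(h,\pi)=-\mathbf e''$ supported in the annulus, with $h=O_2(R^{-q})$ and $\pi=O_1(R^{-1-q})$. Average it over the rotations and add it to $\chi\mathbf u+(1-\chi)\mathbf u'$. The resulting axisymmetric data satisfy $\mu-|j|\ge-o(R^{-3})$ on the annulus.

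\emph{Bending.} Continue the slice as $t=\upsilon y_3\chi_1(s)$, where $s=|y|/R$. Here $0\le\chi_1\le1$ is a fixed function, equal to $1$ for $s\le3/\sqrt{1-\upsilon^2}$ and to $0$ for $s\ge s_1$, with $|\upsilon|(1+|s\chi_1'|)<1$. For large $R$ this slice is spacelike. On $\frac12\le s\le s_1$, the data rescaled by $R$ converge in $C^2\times C^1$ to a fixed slice of Minkowski space. By \eqref{polar}, $\D\ge\mu-|j|-r^{-4}|\beta|^2$. Since $a<2q-1$, it follows that
\[
\D\ge-o(1)\,R^a|x|^{-3-a}\qquad\text{for }|x|\ge R,
\]
uniformly as $R\to\infty$. Elsewhere $\D\ge0$.

\emph{Repair.} Fix a large constant $C_1$, and a smooth function $\varpi$ with $\varpi=0$ for $s\le\frac12$ and $\varpi'>0$ for $s>\frac12$. We require $\varpi'\ge C_1\varpi$ for $s\le s_1$, and $\varpi'=s^{-1-a}$ for large $s$. Put
\[
\varphi=1+\frac\ep R\int_{|y|/R}^\infty\frac{\varpi(s)}{s^2}\,ds,
\]
extended by a constant to the rest of $M$. Then
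\[
-\Delta\varphi-|k||\nabla\varphi|\ge\ep R^{-3}s^{-2}(c\varpi'-C\varpi),
\]
and for $s\ge s_1$ the constant $C$ can be replaced by $C/(Rs^2)$. For large $R$ this is nonnegative everywhere, and at least $c\ep R^a|x|^{-3-a}$ for $|x|\ge R$. Fix $\ep$ and take $R$ large. Since $\varphi\ge1$, inequality \eqref{conformal} shows that $(\varphi^4g,\varphi^2k,\beta)$ has the required properties in the chart $y$. Its mass is $m+2\ep\varpi(\infty)$.
\end{proof}

\subsection{Smoothing along the axis}

\begin{lemma}\label{smooth}
The data constructed in Step 4 of Section \ref{partone} can be perturbed to a reduced data set for $\J$ with the same mass.
\end{lemma}

\begin{proof}
First cut off $\sigma$ and $f$ on a large annulus $R<|x|<2R$. This changes the right side of \eqref{newD} by $O(|x|^{-4})$ for $|x|\ge R$. Since $a<1$, it stays positive, and \eqref{rest} now holds.

The function $\sigma$ vanishes on the axis, but its even extension need not be smooth. Put $\varsigma=\sqrt{x_1^2+\ep^2}$, and use in \eqref{newdata} the functions
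\[
\sigma_\ep(x_1,x_3)=\sigma(\varsigma-\ep,x_3),\qquad t=-C_1\ep\chi\log(\ep+\varsigma).
\]
Here $\chi$ is an invariant cutoff with compact support, equal to $1$ near the support of $\sigma$. Both functions are smooth and even, and $\sigma_\ep=0$ on the axis. So the data are smooth.

On $Q$, the derivatives of $\sigma_\ep-\sigma$ of order at most two are bounded by $C\chi(\ep^2\varsigma^{-3}+\ep)$. As $\ep\to0$, we have $t\to0$ uniformly and $|dt|\le CC_1\chi\ep/\varsigma+o(1)$. Moreover
\[
x_1^{-1}\partial_1\big(x_1\partial_1\log(\ep+\varsigma)\big)=\ep\varsigma^{-3},\qquad
\ep/\varsigma\le\min\big\{1,\ \ep^{1/3}(1+\ep^2\varsigma^{-3})\big\}.
\]
Since $r/x_1$ is smooth and positive, the right side of \eqref{newD} changes by at least
\[
\big(cC_1-C-o(1)\big)\chi\ep^2\varsigma^{-3}-o(1),
\]
and only on a fixed compact set. So it stays positive if $C_1$ is large and then $\ep$ is small.

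Finally, $e^{\sigma_\ep+t}(\hat H-\tr_\Sigma\hat k)=\bar H+\partial_{\bar\nu}(\sigma_\ep+2t)-\tilde\psi$, where $\bar H$ is the mean curvature for $\bga+r^2d\vartheta^2$. On $\Sigma$ we have $\bar\nu(x_1)=O(x_1)$, so $\partial_{\bar\nu}(\sigma_\ep+2t)\to\partial_{\bar\nu}\sigma$ uniformly. Hence the boundary stays strictly trapped.
\end{proof}

\end{document}
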